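# The density of clusters in critical site percolation on the triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean number of open clusters per site in critical site percolation on the triangular lattice is $\frac5{96}-\frac{\sqrt3}{16\pi}$. We deduce this from a formula for the free energy of the loop $O(n)$ model on the hexagonal lattice along the whole dense integrable line, $0<n\le2$, which confirms Baxter's Bethe-ansatz prediction. The proof deforms the lattice by rhombi of variable angles, as in the construction of the discrete stress-energy tensor by Chelkak, Glazman and Smirnov. We show that their star–segment transformation determines the leading eigenvalue of the transfer matrix.

## 1. Introduction

The mean number of clusters per site is the free energy of percolation. Sykes and Essam [SE64] used it in 1964 to predict the critical probabilities of several planar lattices, among them $p_c=1/2$ for site percolation on the triangular lattice.

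For *bond* percolation, the critical value of this quantity was computed by Temperley and Lieb [TL71] on the square lattice, and by Baxter, Temperley and Ashley [BTA78] on the triangular and hexagonal lattices. The answers are algebraic numbers, for instance $(3\sqrt3-5)/2$ on the square lattice [ZFA97]. Exact formulae for bond percolation on cylinders and half-planes continue to appear [Pov21, ABC26].

For *site* percolation on the triangular lattice, only numerical values seem to have been available. Simulations are reported in [ZFA97], and Mertens, Jensen and Ziff [MJZ17] obtained $0.017625277368(2)$ from series expansions. The scaling limit of this model has been known since [Smi01], but it does not determine the constant, which is not universal.

### 1.1. Site percolation: the density of clusters

Declare the sites of the triangular lattice open or closed independently with probability $1/2$. Let $\mathcal C_0$ be the open cluster of the origin, and put
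$$\kappa:=\mathbb E\big[\mathbf 1_{\{0\text{ is open}\}}/|\mathcal C_0|\big].$$
This is the limit of the expected number of open clusters per site in large boxes.

**Theorem 1.** *One has*
$$\kappa=\frac5{96}-\frac{\sqrt3}{16\pi}=0.017625277369\ldots$$

In particular, $\kappa$ is transcendental, unlike its counterparts for bond percolation.

### 1.2. Loop $O(n)$ model: the free energy

Consider an $L\times M$ parallelogram of the triangular lattice, made of $2LM$ triangles. A *loop configuration* is a collection of disjoint cycles of the dual hexagonal lattice inside it. For $n,x>0$, set
$$Z_{L,M}(n,x):=\sum n^{\#\mathrm{loops}}x^{\#\mathrm{edges}},\qquad f(n,x):=\lim_{L,M\to\infty}\frac{\log Z_{L,M}(n,x)}{LM}.$$
The limit exists by supermultiplicativity.

Nienhuis [Nie82] singled out the two lines $x=(2\pm\sqrt{2-n})^{-1/2}$. We study the *dense* one, with the minus sign, parametrised by
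$$n=-2\cos4\lambda,\qquad x=\frac1{2\cos\lambda},\qquad \lambda\in[\tfrac\pi4,\tfrac{3\pi}8).\tag{1.1}$$
At $\lambda=\pi/3$ one has $n=x=1$, and the loops are the percolation interfaces.

**Theorem 2.** *For $n,x$ given by (1.1),*
$$f(n,x)=2\log x+\int_{-\infty}^{\infty}\frac{\sinh(2\lambda t)\,\sinh((\pi-2\lambda)t)}{t\,\sinh(\pi t)\,(2\cosh(2\lambda t)-1)}\,dt .$$

**Remark 1.1.** The free energy on Nienhuis' lines was computed by Baxter [Bax86], see also [BNW89], under the usual assumptions of the Bethe ansatz. The main one is that a particular solution of the Bethe equations gives the leading eigenvalue. Theorem 1 is thus implicit in Baxter's computation, although we have not found the constant recorded. For the six-vertex model such assumptions are justified in [DKK+22]. We know of no earlier proof on the line (1.1).

**Remark 1.2.** The idea behind the proof comes from Chelkak, Glazman and Smirnov [CGS]. They deform the lattice by rhombi of arbitrary angles, including angle zero, and differentiate the star–segment transformation. The outcome is a three-term relation between the stress-energy tensor at a midline and at two edges. In the plane, such relations do not suffice to determine the observable. On a cylinder whose columns are deformed independently, we obtain one three-term relation per column, see (3.6), and these do suffice.

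**Remark 1.3.** Several other ingredients are borrowed. The form (3.2) of the eigenvalue is that of [VR83, BNW89]. Identities of the type (2.3) appear in the off-diagonal Bethe ansatz [HCL+14] and in the fusion hierarchy of [MP19]; the percolation point is studied in [MKP23]. The convex functional in Lemma 3.1 goes back to Yang and Yang [YY69]. Explicit Beth solutions at a stochastic point were used by Stroganov [Str01] and, for cluster densities, by Povolotsky [Pov21].

**Organisation of the paper.** In Section 2 we derive the relations satisfied by the transfer matrices of deformed cylinders. In Section 3 we solve them. Section 4 contains the proofs of Theorems 1 and 2. The appendix lists the cases of the star–segment transformation.

## 2. Combinatorial section

Until Section 4, we take $\lambda\in(\frac\pi4,\frac{3\pi}8)$ and an odd integer $L\ge3$. Loops that wind around the cylinder get the weight
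$$\omega:=-2\cos2\lambda=\sqrt{2-n}>0 .$$
This choice does not affect the free energy. Note that $\omega=1$ at $\lambda=\pi/3$.

### 2.1. Rhombi, triangles and local transformations

We draw a rhombus as a square with sides $S,E,N,W$. The rhombus with *parameter* $u$ has angle $\pi u/3\lambda$ at its corners $NW$ and $SE$; we allow any $u\in\mathbb C$. Nienhuis' weights [Nie90] are as follows.

| arcs in the rhombus | weight |
|---|---|
| none | $w_0(u)=\sin u\sin(3\lambda-u)+\sin2\lambda\sin3\lambda$ |
| $WN$ alone or $SE$ alone | $w_1(u)=\sin2\lambda\sin(3\lambda-u)$ |
| $WS$ alone or $NE$ alone | $w_2(u)=\sin2\lambda\sin u$ |
| $SN$ alone or $WE$ alone | $w_3(u)=\sin u\sin(3\lambda-u)$ |
| $WN$ and $SE$ | $w_4(u)=\sin(2\lambda-u)\sin(3\lambda-u)$ |
| $WS$ and $NE$ | $w_5(u)=\sin u\sin(u-\lambda)$ |

A triangle is either empty, with weight $1$, or contains one arc, with weight $x$. An equality between two tilings means that their total weights agree for every connectivity pattern on the boundary, each inner loop having weight $n$. Put
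$$c(u):=\sin(3\lambda-u)\sin(2\lambda+u).$$
The following properties are read off from the table.

- **(P1)** Reflection in a horizontal or vertical axis replaces $u$ by $3\lambda-u$.
- **(P2)** The rhombus with $u=0$ identifies $W$ with $N$ and $S$ with $E$, and contributes the factor $c(0)$.
- **(P3)** The rhombus with $u=\lambda$ equals $w_0(\lambda)$ times two adjacent triangles, one containing the sides $W,N$ and the other $S,E$. For $u=2\lambda$ the same holds, with the same factor, for the pairs $W,S$ and $N,E$.

View the rhombus as an operator $R(u)$ from the sides $(W,S)$ to the sides $(N,E)$. We use the Yang–Baxter and inversion relations [Nie90, MP19]:
$$R_1(u)R_2(u+v)R_1(v)=R_2(v)R_1(u+v)R_2(u),\qquad R(u)R(-u)=w_4(u)w_4(-u)\,\mathrm{Id}.\tag{2.1}$$
Here $R_i$ acts on positions $i,i+1$ out of three.

**Proposition 2.1 (star–segment transformation [CGS]).** *Place a rhombus with parameter $u+2\lambda$ on top of a rhombus with parameter $u$, and glue a triangle to their two east sides. The resulting pentagon equals $c(u)$ times the following one: a triangle containing the two west sides, glued to the west side of a rhombus with parameter $u+\lambda$.*

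The verification for general $n$ is given in the appendix.

### 2.2. Transfer matrices of deformed cylinders

Stack rows of $L$ rhombi on a cylinder, with no arcs ending on the bottom boundary. The arcs ending on the top boundary form a *link pattern*, considered up to homotopy. Let $\mathcal P$ be the finite set of patterns obtained in this way, and let $\varnothing\in\mathcal P$ be the empty pattern.

Fix $z=(z_1,\dots,z_L)$. The operator $T(u)$ on $\mathbb C^{\mathcal P}$ adds a row whose $j$-th rhombus has parameter $u-z_j$. Each loop closed by this row contributes $n$ if it is contractible and $\omega$ otherwise.

The operators $T(u)$ commute. To see this, insert $R(u-v)R(v-u)$ between two rows, carry one factor around the cylinder using (2.1), and extend to exceptional values of $u-v$ by continuity.

Set
$$A(u):=\prod_jw_4(u-z_j),\qquad B(u):=\prod_jw_3(u-z_j),\qquad C(u):=\prod_jw_5(u-z_j),$$
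$$c_j^\pm:=\prod_{i\ne j}c(\pm(z_j-z_i)).$$

**Definition 2.2.** An entire $\pi$-periodic function $\Lambda$ is *admissible* for $(\lambda,z)$ if
$$\Lambda(u)/B(u)\to1+\omega\quad\text{as }\operatorname{Im}u\to\pm\infty\tag{2.2}$$
and, for every $j$,
$$\begin{aligned}\Lambda(z_j)\,\Lambda(z_j+2\lambda)&=c(0)\,c_j^+\,\Lambda(z_j+\lambda),\\ \Lambda(z_j+3\lambda)\,\Lambda(z_j+\lambda)&=c(0)\,c_j^-\,\Lambda(z_j+2\lambda).\end{aligned}\tag{2.3}$$

An admissible function is a trigonometric polynomial of degree $2L$. The difference of two admissible functions has degree at most $2L-2$.

**Proposition 2.3.** *The matrix-valued function $T$ is $\pi$-periodic and satisfies (2.2) and (2.3).*

*Proof.* Under $u\mapsto u+\pi$, the weights $w_1,w_2$ change sign and the others do not. Rhombi of these two weights are exactly those in which just one of the sides $W,E$ is occupied. A row contains an even number of them, so $T$ is periodic.

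As $\operatorname{Im}u\to\pm\infty$, the ratios $w_k/w_3$, $k=0,\dots,5$, tend to $1,0,0,1,\zeta,\zeta^{-1}$, where $\zeta=-e^{\pm2i\lambda}$. Hence, in the limit, the vertical sides of the row are either all empty or all occupied. The first case gives the identity.

In the second case the row is a circle passing over the strands of the pattern, each crossing being expanded by Kauffman's rule with parameter $\zeta$. Since $n=-\zeta^2-\zeta^{-2}$, this expansion is invariant under the second Reidemeister move [Kau87]. The circle can therefore be pulled down past all the arcs, and it contributes $\omega$. This proves (2.2).

For (2.3), place the row $T(z_j+2\lambda)$ on top of the row $T(z_j)$ and look at column $j$. By (P2) and (P3), up to the factor $c(0)w_0(\lambda)$, it consists of two triangles. One of them is glued to both east sides of column $j-1$.

Move this triangle westwards through the other $L-1$ columns by Proposition 2.1. This gives the factor $c_j^+$ and replaces the two rhombi of column $i$ by a single rhombus with parameter $z_j-z_i+\lambda$.

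The triangle returns to column $j$ from the east. It now contains the sides $S,E$ of that column and is glued to the other triangle, which contains $W,N$. By (P3), these two triangles and the factor $w_0(\lambda)$ form a rhombus with parameter $\lambda$. This is the first identity in (2.3).

By (P1), the left–right reflection maps $T(u)$ to the transfer matrix with argument $3\lambda-u$ and column parameters $(-z_L,\dots,-z_1)$. It turns the first identity into the second. $\square$

### 2.3. The leading eigenvalue

Let $z=0$ and $u=3\lambda/2$. Then all six weights are positive; for $w_0$ this follows from
$$w_0(u)=2\sin^22\lambda\cos\lambda+\sin(u-\lambda)\sin(2\lambda-u).$$
Every pattern can be reached from $\varnothing$, and leads back to $\varnothing$ when capped by its mirror image. The empty row maps $\varnothing$ to itself. Hence $T(3\lambda/2)$ is a primitive matrix.

Its Perron–Frobenius eigenvalue is simple and has a positive left eigenvector $\ell$. This vector depends analytically on $\lambda$ and extends analytically to small $z$. By commutativity,
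$$\ell\,T(u)=\Lambda^{\mathrm{PF}}(u)\,\ell\quad\text{for all }u .$$
By Proposition 2.3, the function $\Lambda^{\mathrm{PF}}$ is admissible.

At the percolation point it is explicit. Put $s:=\sqrt3/2$ and
$$\phi(u):=\prod_j\sin(u-z_j),\quad a(u):=\prod_j(\sin(u-z_j)+s),\quad b(u):=\prod_j(\sin(u-z_j)-s).$$

**Lemma 2.4.** *For $\lambda=\pi/3$ and small $z$, one has $\Lambda^{\mathrm{PF}}=\Lambda_*:=\phi\cdot(a+b)$.*

*Proof.* Here $n=\omega=1$, and
$$w_0=w_3=w_4+w_5=\sin^2u,\qquad w_1=w_2=s\sin u .$$
Fix which of the sides $S,W,E$ of a rhombus are occupied. Its total weight is $\sin^2u$ if $W$ and $E$ are in the same state and $s\sin u$ otherwise, whatever the state of $S$. Therefore every column sum of $T(u)$ equals
$$\phi(u)\operatorname{tr}\prod_j\begin{pmatrix}\sin(u-z_j)&s\\ s&\sin(u-z_j)\end{pmatrix}=\Lambda_*(u).$$
So $(1,\dots,1)$ is a left eigenvector. It is the Perron–Frobenius one at $z=0$, and hence its continuation for small $z$. $\square$

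## 3. The leading eigenvalue via Bethe roots

From now on $z_j=i\eta_j$ with $\eta\in\mathbb R^L$. We construct a second admissible function, check that it equals $\Lambda_*$ at $\lambda=\pi/3$, and show that $\Lambda_*$ has at most one admissible deformation.

### 3.1. Construction of the roots

Put $\mu:=\pi-2\lambda$. For $\gamma\in(0,\frac\pi2)$, let $\theta_\gamma(y):=2\arctan(\cot\gamma\tanh y)$. This function is odd, and
$$e^{-i\theta_\gamma(y)}=\frac{\sin(\gamma-iy)}{\sin(\gamma+iy)},\qquad \theta_\gamma'(y)=\frac{\sin2\gamma}{\sinh^2y+\sin^2\gamma}>0,\qquad\theta_\gamma(+\infty)=\pi-2\gamma .$$
In particular, $(\theta_\lambda+\theta_\mu)(+\infty)=2\lambda$. Given real $y_1,\dots,y_{L-1}$, define the strictly increasing function
$$Y(y):=\sum_{i=1}^L\theta_\lambda(y-\eta_i)+\sum_{k=1}^{L-1}(\theta_\lambda+\theta_\mu)(y-y_k).$$
The Bethe equations are
$$Y(y_j)=\pi(2j-L),\qquad j=1,\dots,L-1.\tag{3.1}$$

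**Lemma 3.1.** *The system (3.1) has a unique real solution. It is real-analytic in $(\lambda,\eta)$ and satisfies $y_1<\dots<y_{L-1}$. If $\eta=0$, then $y_{L-j}=-y_j\ne0$ for all $j$.*

*Proof.* Let $\Theta_\gamma(y):=\int_0^y\theta_\gamma$. The solutions are the critical points of
$$\mathcal A(y):=\sum_{i,j}\Theta_\lambda(y_j-\eta_i)+\sum_{j<k}(\Theta_\lambda+\Theta_\mu)(y_k-y_j)-\pi\sum_j(2j-L)y_j .$$
The Hessian of $\mathcal A$ is positive definite. We also have $\Theta_\gamma(y)\ge(\pi-2\gamma)|y|-O(1)$ and $\sum_{j<k}|y_k-y_j|\ge\sum_j(2j-L)y_j$. Hence
$$\mathcal A(y)\ge\mu\sum_j\big(L|y_j|-(2j-L)y_j\big)-O(1)\ge2\mu\sum_j|y_j|-O(1).$$
So there is exactly one critical point, and it is analytic by the implicit function theorem. The ordering follows from the monotonicity of $Y$, and the symmetry from uniqueness. As $L-1$ is even, no root vanishes at $\eta=0$. $\square$

Let $q(u):=\prod_k\sin(u-iy_k)$, a $\pi$-periodic function, and define
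$$\Lambda^{\mathrm B}(u):=A(u)\frac{q(u+\lambda)}{q(u-\lambda)}+B(u)\frac{q(u)\,q(u-3\lambda)}{q(u-\lambda)\,q(u-2\lambda)}+C(u)\frac{q(u-4\lambda)}{q(u-2\lambda)}.\tag{3.2}$$

**Lemma 3.2.** *For small $\eta$, the function $\Lambda^{\mathrm B}$ is admissible.*

*Proof.* Let $v=iy_k$. Both $(A/B)(v+\lambda)$ and $(B/C)(v+2\lambda)$ equal $\exp(-i\sum_i\theta_\lambda(y_k-\eta_i))$. Since $L-1$ is even,
$$\frac{q(v-\lambda)\,q(v+2\lambda)}{q(v+\lambda)\,q(v-2\lambda)}=\exp\Big(-i\sum_l(\theta_\lambda+\theta_\mu)(y_k-y_l)\Big).$$
Therefore each of the residues of (3.2) at $v+\lambda$ and $v+2\lambda$ vanishes if and only if
$$e^{-iY(y_k)}=-1.\tag{3.3}$$
This holds by (3.1), so $\Lambda^{\mathrm B}$ is entire. It is clearly $\pi$-periodic.

As $\operatorname{Im}u\to\pm\infty$, the three terms of $\Lambda^{\mathrm B}/B$ tend to $-e^{\pm2i\lambda}$, $1$ and $-e^{\mp2i\lambda}$. This gives (2.2).

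Fix $j$ and write $q_k=q(z_j+k\lambda)$, $A_k=A(z_j+k\lambda)$, and so on. For small $\eta$ we have $q_0\ne0$. Since $B_0=C_0=C_1=A_2=A_3=B_3=0$,
$$\Lambda^{\mathrm B}_0=A_0\frac{q_1}{q_{-1}},\qquad \Lambda^{\mathrm B}_1=A_1\frac{q_2}{q_0}+B_1\frac{q_1q_{-2}}{q_0q_{-1}},$$
$$\Lambda^{\mathrm B}_3=C_3\frac{q_{-1}}{q_1},\qquad \Lambda^{\mathrm B}_2=B_2\frac{q_2q_{-1}}{q_0q_1}+C_2\frac{q_{-2}}{q_0}.$$
From the table of weights,
$$\frac{B_2}{A_1}=\frac{C_2}{B_1}=r:=\prod_i\frac{\sin(2\lambda+z_j-z_i)}{\sin(2\lambda-z_j+z_i)} .$$
Thus $\Lambda^{\mathrm B}_2=r\,(q_{-1}/q_1)\,\Lambda^{\mathrm B}_1$. Now (2.3) follows from $A_0r=c(0)c_j^+$ and $C_3/r=c(0)c_j^-$. $\square$

### 3.2. The percolation point

**Lemma 3.3.** *For $\lambda=\pi/3$, the function $q$ is proportional to $a-b$, and $\Lambda^{\mathrm B}=\Lambda_*$.*

*Proof.* Since $L$ is odd, $Q:=a-b$ is a $\pi$-periodic trigonometric polynomial of degree at most $L-1$. On the imaginary axis,
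$$\frac ab(iy)=-\exp\Big(2i\sum_j\arctan\frac{\sinh(y-\eta_j)}s\Big).$$
The sum increases from $-L\pi/2$ to $L\pi/2$. So $Q$ has $L-1$ distinct imaginary zeros, and these are all its zeros modulo $\pi$.

We claim that (3.2), with $Q$ in place of $q$, equals $\Lambda_*$. Let the subscripts $\pm$ denote shifts of $u$ by $\pm\pi/3$. Then $A=\phi\phi_+$, $B=\phi^2$ and $C=\phi\phi_-$, so the claim reads
$$(a+b)\,Q_+Q_--\phi_+Q_+^2-\phi_-Q_-^2=\phi\,Q^2.\tag{3.4}$$
Put $h_k(u):=\prod_j\sqrt2\sin(\frac{u-z_j}2+\frac{k\pi}6)$. The shift by $\pi/3$ sends $h_k$ to $h_{k+1}$, and $h_{k+6}=-h_k$. We have
$$a=h_1h_2,\quad b=-h_4h_5,\quad \phi=h_0h_3,\quad\phi_+=h_1h_4,\quad\phi_-=-h_2h_5,$$
$$Q_+=h_2h_3-h_0h_5,\qquad Q_-=h_0h_1+h_3h_4 .$$
The left-hand side of (3.4) therefore factorises as
$$(h_2Q_--h_4Q_+)(h_1Q_++h_5Q_-)=(h_0Q)(h_3Q),$$
which proves the claim.

As $\Lambda_*$ has no poles, the zeros of $Q$ satisfy (3.3). The corresponding function $Y$ is strictly increasing and $|Y|<\pi L-2\lambda$. There are exactly $L-1$ odd multiples of $\pi$ in this range. Hence the ordered zeros solve (3.1), and Lemma 3.1 concludes the proof. $\square$

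### 3.3. Rigidity under infinitesimal deformations

**Proposition 3.4.** *Let $\eta$ be small and have distinct coordinates. Let $\Lambda$ and $\tilde\Lambda$ be two families of admissible functions, analytic in $\lambda$ near $\pi/3$ and equal to $\Lambda_*$ at $\lambda=\pi/3$. Then $\Lambda=\tilde\Lambda$.*

*Proof.* Put $\varepsilon:=\lambda-\pi/3$ and suppose that
$$\Lambda-\tilde\Lambda=\varepsilon^kD+O(\varepsilon^{k+1}),\qquad k\ge1,\quad D\ne0 .$$
The function $D$ is a $\pi$-periodic trigonometric polynomial of degree at most $2L-2$.

*Step 1: a three-term relation.* For small $\eta$, the function $\Lambda_*$ does not vanish at $z_j+\pi/3$ or $z_j+2\pi/3$. So we may rewrite (2.3) as
$$\Lambda(z_j)=c(0)X_j^+,\qquad\Lambda(z_j+3\lambda)=c(0)X_j^-,\qquad X_j^\pm:=c_j^\pm\Big(\frac{\Lambda(z_j+\lambda)}{\Lambda(z_j+2\lambda)}\Big)^{\pm1},\tag{3.5}$$
and likewise for $\tilde\Lambda$.

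We first compute $X_j^\pm$ at $\varepsilon=0$. The function $b$ vanishes at $z_j+\pi/3$ and $z_j+2\pi/3$. Moreover, at $\lambda=\pi/3$,
$$\sin(u+\tfrac\pi3)\big(\sin(u+\tfrac\pi3)+s\big)=(\sin u+s)\big(\sin(u+\tfrac{2\pi}3)+s\big),$$
$$c(u)c(-u)=\sin^2u\,(\sin^2u-s^2).$$
It follows that
$$X_j^\pm=\prod_{i\ne j}\sin(z_j-z_i)\big(\sin(z_j-z_i)\pm s\big).$$
Hence $s(X_j^++X_j^-)=\phi'(z_j)\,Q(z_j)$, where $Q=a-b$ as before.

Next, $c(0)=-3s\varepsilon+O(\varepsilon^2)$. The quantities $X_j^\pm$ for the two families differ by $\pm\varepsilon^kX_j^\pm\xi_j+O(\varepsilon^{k+1})$, where
$$\xi_j:=\frac D{\Lambda_*}(z_j+\tfrac\pi3)-\frac D{\Lambda_*}(z_j+\tfrac{2\pi}3).$$
The first equation in (3.5) then gives $D(z_j)=0$ for all $j$. Thus $D=\phi P$, where $P$ is a trigonometric polynomial of degree at most $L-2$ with $P(u+\pi)=-P(u)$.

Now subtract the first equation in (3.5) from the second, and use $\Lambda(z_j+3\lambda)=\Lambda(z_j+3\varepsilon)$. Comparing the two families at order $\varepsilon^{k+1}$ gives
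$$D'(z_j)=s(X_j^++X_j^-)\,\xi_j ,$$
that is, $P(z_j)=Q(z_j)\,\xi_j$.

Put $\psi:=P/Q$, and note that $Q(z_j)\ne0$ for small $\eta$. At the two points entering $\xi_j$ we have $b=0$, so $D/\Lambda_*=\psi$ there. Therefore
$$\psi(z_j)=\psi(z_j+\tfrac\pi3)-\psi(z_j+\tfrac{2\pi}3),\qquad j=1,\dots,L.\tag{3.6}$$

*Step 2: counting zeros.* Let
$$\Psi(u):=\psi(u)-\psi(u+\tfrac\pi3)+\psi(u+\tfrac{2\pi}3).$$
Since $\psi(u+\pi)=-\psi(u)$, we have $\Psi(u+\pi/3)=-\Psi(u)$. By (3.6), $\Psi$ has at least $3L$ zeros modulo $\pi$. On the other hand,
$$\Psi(u)\,Q(u)\,Q(u+\tfrac\pi3)\,Q(u+\tfrac{2\pi}3)$$
is a trigonometric polynomial of degree at most $3L-4$. Hence $\Psi\equiv0$.

The poles of $\psi$ lie on $i\mathbb R+\pi\mathbb Z$, where the other two terms of $\Psi$ are regular. So $\psi$ is entire. It is also $2\pi$-periodic and tends to $0$ as $\operatorname{Im}u\to\pm\infty$. Thus $\psi=0$ and $D=0$, a contradiction. $\square$

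**Theorem 3.** *Let $\lambda\in(\frac\pi4,\frac{3\pi}8)$, let $L\ge3$ be odd, and let $z=0$. Then*
$$\Lambda^{\mathrm{PF}}(\lambda)=2\,(\sin\lambda\sin2\lambda)^L\prod_{k:\,y_k>0}\Big(1+\frac{\sin^22\lambda}{\sinh^2y_k}\Big),$$
*where $(y_k)$ is the solution of (3.1).*

*Proof.* Both $\Lambda^{\mathrm{PF}}$ and $\Lambda^{\mathrm B}$ are admissible and analytic in a neighbourhood of $(\lambda,\eta)=(\pi/3,0)$. By Lemmas 2.4 and 3.3 and Proposition 3.4, they coincide there when the $\eta_j$ are distinct. By continuity, they also coincide at $\eta=0$.

At $\eta=0$, both are real-analytic in $\lambda$ on the whole interval, so they agree on it. It remains to evaluate (3.2) at $u=\lambda$. Here $q$ is even, $C(\lambda)=0$ and $A(\lambda)=B(\lambda)=(\sin\lambda\sin2\lambda)^L$. The value is $2A(\lambda)q(2\lambda)/q(0)$, as stated. $\square$

## 4. Convergence theorems

In this section $z=0$, and $L\to\infty$ along odd integers. Constants may depend on $\lambda$.

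### 4.1. Convergence of the Bethe roots

We write $\hat h(t):=\int h(y)e^{2ity}dy$ and use the classical formula
$$\widehat{\theta_\gamma'}(t)=2\pi\,\frac{\sinh((\pi-2\gamma)t)}{\sinh\pi t}.\tag{4.1}$$

**Lemma 4.1.** *The measures $L^{-1}\sum_k\delta_{y_k}$ converge weakly to the probability measure with the bounded density $\rho$ given by $\hat\rho(t)=1/(2\cosh2\lambda t-1)$. Moreover, $|y_j|\ge c\,|2j-L|/L$ for some $c>0$.*

*Proof.* Put
$$F_L(y):=\frac1L\Big(\#\{k:y_k\le y\}-\frac{L-1}2\Big),\qquad K:=\frac{\theta_\lambda'+\theta_\mu'}{2\pi}.$$
The function $Y$ is increasing, satisfies (3.1), and obeys $|Y|<\pi L$. Hence $|F_L-Y/(2\pi L)|\le1/(2L)$.

Integration by parts gives
$$\frac Y{2\pi L}=\frac{\theta_\lambda}{2\pi}+K*F_L .$$
The boundary terms cancel because $F_L(-\infty)=-F_L(+\infty)$ and $\theta_\lambda+\theta_\mu$ is odd.

We have $K>0$ and $\int K=2\lambda/\pi<1$. So the equation $F=\theta_\lambda/(2\pi)+K*F$ has a unique bounded solution, and $\|F_L-F\|_\infty=O(1/L)$. Its derivative
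$$\rho=\frac1{2\pi}\sum_{m\ge0}K^{*m}*\theta'_\lambda$$
is positive and bounded. By (4.1),
$$1-\hat K(t)=\frac{\sinh\pi t-\sinh\mu t-\sinh((4\lambda-\pi)t)}{\sinh\pi t}=\frac{\sinh\mu t}{\sinh\pi t}\,(2\cosh2\lambda t-1).$$
This gives the stated formula for $\hat\rho$.

The last claim follows from (3.1), since $Y(0)=0$ and $Y'=O(L)$. $\square$

### 4.2. Proof of Theorem 2

The function $f$ is convex in $(\log n,\log x)$, hence continuous. We may therefore assume that $\lambda>\pi/4$.

*From the plane to the cylinder.* Let $Z^{\mathrm{cyl}}_{L,M}$ be the sum of the entries of the vector $w_0(\lambda)^{-LM}\,T(\lambda)^M\varnothing$. By (P3), it is the partition function of the model on a hexagonal cylinder with empty bottom boundary and free top boundary. In particular, $Z^{\mathrm{cyl}}_{L,M}\ge Z_{L,M}$.

Conversely, a configuration on the cylinder is the set of interfaces of a unique colouring of the sites in which the bottom row is closed. Declare closed all sites on the top row and on one vertical seam. The result is a configuration counted by $Z_{L,M}$.

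This operation changes $O(L+M)$ triangles, and all non-contractible loops pass through the changed ones. So it changes the weight by a factor $e^{O(L+M)}$, and each image has $e^{O(L+M)}$ preimages. Thus
$$\log Z^{\mathrm{cyl}}_{L,M}=\log Z_{L,M}+O(L+M).$$
The vector $\ell$ is positive and $\ell\,T(\lambda)=\Lambda^{\mathrm{PF}}(\lambda)\,\ell$. Letting $M\to\infty$ and then $L\to\infty$, we obtain
$$f(n,x)=\lim_{L\to\infty}\frac1L\log\frac{\Lambda^{\mathrm{PF}}(\lambda)}{w_0(\lambda)^L}.$$

*Evaluation of the limit.* Since $\sin\lambda\sin2\lambda=x^2w_0(\lambda)$, Theorem 3 gives
$$f(n,x)=2\log x+\lim_{L\to\infty}\frac1L\sum_{k=1}^{L-1}g(y_k),\qquad g(y):=\frac12\log\Big(1+\frac{\sin^2\mu}{\sinh^2y}\Big).$$
By the last claim of Lemma 4.1, the roots in $[-\delta,\delta]$ contribute $O(\delta\log(1/\delta))$, uniformly in $L$. Away from the origin, $g$ is bounded and continuous. Hence the limit equals $\int g\rho$.

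Finally, $g=\frac12\int_0^\mu\theta'_\gamma\,d\gamma$, so (4.1) yields
$$\hat g(t)=\frac{\pi\sinh\mu t\,\sinh2\lambda t}{t\,\sinh\pi t}.$$
Parseval's identity $\int g\rho=\pi^{-1}\int\hat g\hat\rho$ completes the proof. $\square$

### 4.3. Proof of Theorem 1

Consider critical percolation in the $L\times L$ parallelogram with closed boundary sites. Then
$$Z_{L,L}(n,x)=2^{(L-1)^2}\,\mathbb E\big[n^{\#\mathrm{loops}}x^{\#\mathrm{edges}}\big].$$
The loops are the outer boundaries of the clusters, open or closed, other than the boundary cluster. So their expected number is $(2\kappa+o(1))L^2$. The expected number of edges is $(\frac32+o(1))L^2$. By Jensen's inequality,
$$f(n,x)\ge\log2+2\kappa\log n+\tfrac32\log x,$$
with equality at $n=x=1$.

Along the line (1.1), both sides are differentiable in $\lambda$, the left one by Theorem 2. Their derivatives must therefore agree at $\lambda=\pi/3$. At this point $n'=-4\sqrt3$ and $x'=\sqrt3$. Writing $I(\lambda)$ for the integral in Theorem 2, we get
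$$2\sqrt3+I'(\tfrac\pi3)=-8\sqrt3\,\kappa+\tfrac{3\sqrt3}2 .\tag{4.2}$$

To compute $I'$, put $w=2\lambda t$ and $\beta=\pi/(2\lambda)$. Then
$$I=\int_{\mathbb R}\frac{\sinh w\,(\cosh w-\sinh w\coth\beta w)}{w\,(2\cosh w-1)}\,dw,\qquad
\frac{dI}{d\beta}=\int_{\mathbb R}\frac{\sinh^2w\;dw}{\sinh^2(\beta w)\,(2\cosh w-1)}.$$
At $\beta=3/2$, with $X:=2\cosh w$, the last integrand equals
$$\frac{X+2}{(X+1)^2(X-1)}=\frac3{4(X-1)}-\frac3{4(X+1)}-\frac1{2(X+1)^2}.$$
We use the formula $\int_{\mathbb R}dw/(X+2\cos\alpha)=\alpha/\sin\alpha$ and its derivative in $\alpha$. They give
$$\frac{dI}{d\beta}=\frac34\cdot\frac{4\pi}{3\sqrt3}-\frac34\cdot\frac{2\pi}{3\sqrt3}-\frac12\Big(\frac23-\frac{2\pi}{9\sqrt3}\Big)=\frac{11\pi}{18\sqrt3}-\frac13 .$$
Since $d\beta/d\lambda=-9/(2\pi)$, we obtain
$$I'(\tfrac\pi3)=\frac3{2\pi}-\frac{11\sqrt3}{12}.$$
Substituting this into (4.2) gives $\kappa=\frac5{96}-\frac{\sqrt3}{16\pi}$. $\square$

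## Appendix. The star–segment transformation for general $n$

Label the sides of the pentagon of Proposition 2.1 by $S,W_1,W_2,N,E$, with $W_1$ below $W_2$. Write $w_k,w_k',w_k''$ for the weights at $u$, $u+\lambda$, $u+2\lambda$, and write $c=c(u)$.

By (P1), the statement is invariant under the up–down reflection combined with $u\mapsto\lambda-u$. This reduces the 21 boundary patterns to the following 13.

| pattern | identity |
|---|---|
| empty | $w_0w_0''+nx\,w_2w_1''=c\,w_0'$ |
| $SN$ | $w_3w_3''+x\,w_1w_2''=c\,w_3'$ |
| $W_1W_2$ | $w_1w_2''+x\,w_3w_3''=cx\,w_0'$ |
| $SE$ | $x(w_1w_0''+w_3w_1'')=c\,w_1'$ |
| $SW_1$ | $w_2w_0''+x(w_4+nw_5)w_1''=cx\,w_2'$ |
| $SW_2$ | $w_3w_2''+x\,w_1w_3''=cx\,w_2'$ |
| $W_1E$ | $x(w_3w_0''+w_1w_1'')=cx\,w_3'$ |
| $SW_1,\ W_2N$ | $w_2w_1''+x(w_4w_4''+nw_5w_4''+w_5w_5'')=0$ |
| $W_1W_2,\ SN$ | $x\,w_4w_5''=cx\,w_3'$ |
| $W_1W_2,\ NE$ | $x\,w_1w_5''=cx\,w_2'$ |
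| $W_2N,\ W_1E$ | $x(w_3w_1''+w_1w_4'')=0$ |
| $SW_2,\ NE$ | $x\,w_3w_5''=cx\,w_5'$ |
| $W_2N,\ SE$ | $x(w_1w_1''+w_3w_4'')=cx\,w_4'$ |

Each identity follows from the product-to-sum formulae after substituting (1.1).
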